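\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\re}{Re}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cW}{\mathcal W}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\vt}{\vartheta}
\newcommand{\ba}{\mathbf a}
\newcommand{\step}[1]{\par\smallskip\noindent\textbf{#1}}

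\title{Stable finite-time singularities of the Calabi flow\\ in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that in every sufficiently large dimension, each K\"ahler class of each compact K\"ahler manifold contains a nonempty open set of metrics whose Calabi flow becomes singular in finite time. Thus Chen's long-time existence conjecture fails even for generic initial data. The singularities are of Type~I and keep the Sobolev constants bounded. They are modelled on a shrinking soliton on $\C^n$, which we construct and show to be stable under perturbations with no symmetry.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}

The Calabi flow \cite{Calabi} deforms a K\"ahler metric within its class, with the aim of reaching a constant scalar curvature K\"ahler (cscK) or extremal metric. It was recently found that the flow can become singular in finite time. This paper concerns whether such singularities can be avoided by perturbing the initial metric.

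Let $(M,\omega)$ be a compact K\"ahler manifold of complex dimension $n$, and let $\cH_\omega$ be the set of smooth functions $\varphi$ with $\omega_\varphi=\omega+\ddb\varphi>0$. Write $R_\varphi$ for the scalar curvature, $\underline R$ for its average, and $d\mu_\varphi$ for the volume form normalised to have mass one. The Calabi flow and the Calabi energy are
\begin{equation}\label{eq:flow}
 \partial_t\varphi=R_\varphi-\underline R,\qquad
 \cC(\varphi)=\int_M(R_\varphi-\underline R)^2\,d\mu_\varphi .
\end{equation}
Much of the work on \eqref{eq:flow} has been guided by the following conjecture.

\begin{conjecture}[X.~X.~Chen]\label{conj}
The solution of \eqref{eq:flow} starting at any $\varphi_0\in\cH_\omega$ is smooth for all $t\ge0$.
\end{conjecture}

For $n=1$ this is a theorem of Chru\'sciel \cite{Chrusciel}. In any dimension, Chen and He \cite{ChenHe} proved short-time existence and stability of cscK metrics. The flow continues while the scalar curvature is bounded, by Chen and Cheng \cite{ChenCheng}, or bounded in $L^p$ with $p>n$, by Li, Zhang, and Zheng \cite{LZZ}. Global weak solutions were constructed by Streets \cite{Streets} and studied by Berman, Darvas, and Lu \cite{BDL}. For $n=2$, Li, Wang, and Zheng \cite{LWZ} showed that a bound on the Sobolev constants excludes finite-time singularities, and Li and Wang \cite{LW} deduced long-time existence for small Calabi energy in cscK classes. Chen, Li, Wang, and Zheng \cite{CLWZ} then proved Conjecture~\ref{conj} for all K\"ahler surfaces.

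In higher dimensions the conjecture is false. The preprint \cite{OpenAI} of OpenAI constructs a singular $U(10)$-invariant flow on $\mathbb{CP}^{10}$ from a shrinking soliton whose existence is certified by computer. According to \cite[Section~1.1]{CLWZ}, Kitamura has since reported examples on $\mathbb{CP}^7$ with small Calabi energy. The construction in \cite{OpenAI} selects the initial metric so as to cancel any growing modes, and it asserts no stability, even among invariant metrics. It therefore leaves open whether Conjecture~\ref{conj} holds for a dense set of initial data. For finding canonical metrics this generic form would serve as well as the original one, and it is plausible because the flow preserves the K\"ahler class and decreases a convex functional.

In this paper we show that the generic form is false as well, on every manifold of large dimension. By the Sobolev constant we mean the constant of the embedding $W^{1,2}\subset L^{2n/(n-1)}$.

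\begin{theorem}\label{thm:main}
There is an integer $n_0$ such that for each $n\ge n_0$ there is a complete $U(n)$-invariant shrinking Calabi soliton $g_S$ on $\C^n$ with the following property. Let $(M,\omega)$ be a compact K\"ahler manifold of dimension $n$, and let $\varphi\in\cH_\omega$, $\varepsilon>0$ and $0<\alpha<1$. Then there is a nonempty set
\[
 \mathcal U\subset\{\varphi_0\in\cH_\omega:\ \|\varphi_0-\varphi\|_{L^\infty}+|\cC(\varphi_0)-\cC(\varphi)|<\varepsilon\},
\]
open in the $C^{4,\alpha}$ topology of $\cH_\omega$, such that the Calabi flow $g(t)$ starting at any $\varphi_0\in\mathcal U$ has maximal existence time $T<\varepsilon$. Moreover, for some point $p\in M$:
\begin{enumerate}
\item $|\Rm|\le C(T-t)^{-1/2}$ on $M$, and $|\Rm|$ stays bounded on compact subsets of $M\setminus\{p\}$;
\item $(M,(T-t)^{-1/2}g(t),p)$ converges smoothly to $(\C^n,g_S,0)$ as $t\to T$, and $(T-t)^{1/2}R(p,t)$ has a positive limit;
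\item the Sobolev constants of $g(t)$ are bounded on $[0,T)$.
\end{enumerate}
\end{theorem}

Since $\mathcal U$ is open, it meets every dense family of initial metrics. In particular, algebraic initial data do not escape the singularity.

\begin{corollary}\label{cor:main}
Let $(M,\omega)$ be a compact K\"ahler manifold of dimension $n\ge n_0$.
\begin{enumerate}
\item The potentials whose Calabi flow exists for all time are not $C^\infty$-dense in any nonempty sublevel set $\{\cC<c\}$.
\item Suppose that $[\omega]=2\pi c_1(\mathcal L)$ for a line bundle $\mathcal L$. For all large $j$ there is a nonempty open set of bases $(S_a)$ of $H^0(M,\mathcal L^j)$ for which the Calabi flow starting at $j^{-1}\ddb\log\sum|S_a|^2$ becomes singular in finite time.
\end{enumerate}
\end{corollary}

\begin{remark}
To our knowledge $g_S$ is the first stable singularity model for the Calabi flow. For the Ricci flow, the corresponding statement about the Feldman--Ilmanen--Knopf soliton is due to Shin \cite{Shin} and to Kim and Ozuch \cite{KO}. Theorem~\ref{thm:main} also shows that the Sobolev criterion of \cite{LWZ} and the small energy theorem of \cite{LW} fail on open sets in high dimensions. Our proof uses no computer calculation, but $n_0$ comes from a compactness argument and is not explicit. We do not address Conjecture~\ref{conj} in the remaining dimensions $3\le n\le6$.
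\end{remark}

We outline the proof of Theorem~\ref{thm:main}. The soliton solves the radial equation of \cite{OpenAI}, but we obtain it by letting $n\to\infty$. It consists of a cap, close to the Fubini--Study metric on $\C^n\subset\mathbb{CP}^n$, joined by a thin neck to an almost Euclidean exterior. We find it by shooting on the scalar curvature at the origin. Near the neck it converges, after rescaling, to a convex solution of the integral equation \eqref{eq:limit}.

The main point is that the only nondecaying modes of the linearised flow come from symmetries. Otherwise there is an adjoint eigenfunction, with eigenvalue $\re\lambda<9/8$, which annihilates the symmetry modes. By comparison with the flat equation it concentrates at the edge of the cap. Energy estimates then leave two candidates, which change the length of the neck and tilt it. Exact integral identities show that their eigenvalues tend to $3/2$ and $2$, a contradiction. Finally we graft the soliton into $M$ by a Wa\.zewski argument, as Stolarski \cite{Stolarski} did for Ricci shrinkers. As in the work of Biernat, Donninger, and Sch\"orkhuber \cite{BDS} on stable blow-up, we vary the symmetry parameters of the model and keep the initial metric fixed.

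The paper is organised as follows. Section~\ref{sec:prelim} derives the soliton equation and its linearisation. We construct the soliton in Section~\ref{sec:soliton} and prove its linear stability in Section~\ref{sec:linear}. Theorem~\ref{thm:main} and Corollary~\ref{cor:main} are proved in Section~\ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

We use the complex Laplacian $\Delta=g^{j\bar k}\partial_j\partial_{\bar k}$ and $R=-\Delta\log\det g$. Omitting $\underline R$ from \eqref{eq:flow} does not change the metrics, so we work with $\partial_t\varphi=R_\varphi$. Let $\cD v=\bar\partial\nabla^{1,0}v$, and let $L$ be the real part of $\cD^*\cD$, extended complex linearly. By \cite[Section~4.1]{Sz}, the operator $\cD^*\cD$ and the linearised scalar curvature are
\begin{equation}\label{eq:L}
 \cD^*\cD v=Lv+\tfrac12g^{j\bar k}(R_jv_{\bar k}-R_{\bar k}v_j),\qquad
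 \delta R(v)=-Lv+\tfrac12g^{j\bar k}(R_jv_{\bar k}+R_{\bar k}v_j).
\end{equation}
In Sections~\ref{sec:soliton} and~\ref{sec:linear}, $n$ is large, $o(1)$ refers to $n\to\infty$, and the positive constants $C,c$ are independent of $n$ unless stated otherwise. On $\C^n$, Stirling's formula gives
\begin{equation}\label{eq:stirling}
 \operatorname{vol}\{|\zeta|^2\le r\}=e^{O(n)}(r/n)^n,\qquad
 \int(1+|\xi|)^6e^{-|\xi|^4/16}\,d\xi\le e^{Cn}n^{-n/2}.
\end{equation}

\subsection{Shrinking solitons}

Let $\Phi$ be a $U(n)$-invariant K\"ahler potential on $\C^n$. As in the momentum construction \cite{HS}, put
\[
 \rho=\log|z|^2,\qquad x=\Phi_\rho,\qquad \theta=\Phi_{\rho\rho}/x,\qquad \psi=1-\theta,\qquad D=x\partial_x .
\]
The metric has eigenvalues $x/|z|^2$, with multiplicity $n-1$, and $x\theta/|z|^2$. Hence $R=x^{1-n}(x^n\psi)''$. In the coordinates $\zeta=\sqrt x\,z/|z|$ the volume form is Euclidean and $D$ is half the Euler field. In these coordinates the metric differs from the flat one only by the factors $\theta^{-1}$ and $\theta$ in the radial and Hopf directions.

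By a \emph{soliton} we mean a smooth solution on $[0,\infty)$, for a constant $\kappa>0$, of
\begin{equation}\label{eq:ode}
 (x^n\psi)''=x^{n-1}R,\qquad 2R'=\kappa-\frac1\theta,
\end{equation}
such that $\theta>0$, $\theta(0)=1$, and $D^i(\theta-1/\kappa)=O(x^{-2})$ at infinity for all $i\ge0$. Given a soliton, define $\rho$ by $d\rho=dx/(x\theta)$ and set $\Phi=\kappa x-2R$. Then $|z|^2=e^\rho$ is $x$ times a smooth positive function, and $\Phi_\rho=x$. Thus $\Phi$ is a smooth K\"ahler potential with profile $\theta$, and
\[
 \Phi_t(z)=|t|^{1/2}\Phi(|t|^{-\kappa/4}z),\qquad t<0,
\]
solves $\partial_t\Phi_t=R(\Phi_t)$. At infinity $\rho=\kappa\log x+\mathrm{const}+O(x^{-2})$ and $\Phi=\kappa x+O(x^{-1})$, with all derivatives. Therefore $\Phi_t$ extends smoothly to $(\C^n\times(-\infty,0])\setminus\{(0,0)\}$, and $\Phi_0$ is a positive multiple of $|z|^{2/\kappa}$.

\subsection{The linearised flow}

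Let $\tau=|t|$ and $\sigma=-\frac12\log\tau$. Write $u=\tau^{\beta/2}v(\tau^{-\kappa/4}z,\sigma)$ for a constant $\beta$. By \eqref{eq:L} and \eqref{eq:ode}, the equation $\partial_tu=\delta R(u)$ along $\Phi_t$ becomes
\begin{equation}\label{eq:B}
 \partial_\sigma v=-(\cB-\beta)v,\qquad \cB=2L+D.
\end{equation}
The flow is invariant under time translations, affine maps, and the addition of pluriharmonic functions. This gives the following linearly independent eigenfunctions of $\cB$:
\begin{equation}\label{eq:gauge}
\begin{array}{c|cccccc}
 \text{function}&R&1&z_i,\ \bar z_i&\partial_i\Phi,\ \partial_{\bar i}\Phi&z_i\partial_j\Phi=\zeta_i\bar\zeta_j&z_iz_j,\ \bar z_i\bar z_j\\ \hline
 \text{eigenvalue}&-1&0&\kappa/2&1-\kappa/2&1&\kappa
\end{array}
\end{equation}
Here we assume $R(0)\ne0$. We denote their span by $\cG$.

\begin{lemma}\label{lem:form}
Let $w=f(x)Y$, where $Y$ is a spherical harmonic of bidegree $(l,m)$ with $l\le m$, normalised so that $\|w\|^2=\int|f|^2x^{n-1}dx$. Put
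\[
 \nu=\frac{m-l}2,\qquad \nabla=\partial_x+\frac{\nu}{x\theta},\qquad \Lambda_1=m(l+n-1),\qquad \Lambda_2=\Lambda_1(m-1)(l+n).
\]
Then
\begin{equation}\label{eq:form}
 \langle Lw,w\rangle=\int_0^\infty\Big[x^2\theta^2|\nabla^2f|^2+2\Lambda_1\theta\Big|\nabla f-\frac fx\Big|^2+\Big(\frac{\Lambda_2}{x^2}-\nu R'\Big)|f|^2\Big]x^{n-1}dx .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:L}, $Lw=\cD^*\cD w-\nu R'w$. Write $w=G(x)Y_0$ with $G=e^{\nu\rho}f$. The function $Y_0=e^{-\nu\rho}Y$ is holomorphic on each punctured line through the origin. We have
\[
 \nabla^{1,0}w=G'Y_0\,z^j\partial_j+(G/x)Y_0^\sharp,
\]
where $Y_0^\sharp$ is the horizontal gradient with respect to $\ddb\rho$. So the symmetric tensor $\cD w$ has a vertical block of norm $x\theta|G''Y_0|$ and two mixed blocks of norm $\theta^{1/2}|G'-G/x||\bar\partial Y_0|$. Its horizontal block is $G/x$ times a tensor independent of $G$ and $\theta$. This gives \eqref{eq:form} for some constants $\Lambda_1,\Lambda_2$.

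To compute them take $\theta=1$ and $G=x^m$, so that $w$ is a harmonic polynomial. On the unit sphere such polynomials satisfy $\int|\bar\partial w|^2=m(l+m+n-1)\int|w|^2$. The left side is $(m^2+\Lambda_1)\int|w|^2$, which gives $\Lambda_1$. Applying the same identity to the components of $\bar\partial w$ gives $\Lambda_2$.
\end{proof}

\section{Construction of the soliton}\label{sec:soliton}

Put $k=1-1/\kappa$ and $J=(\psi,D\psi/n)$. The second equation in \eqref{eq:ode} reads $2R'=(1-k)^{-1}-(1-\psi)^{-1}$.

\subsection{The exterior region}

The first lemma applies to solutions of \eqref{eq:ode} with $|\psi|,|k|\le\frac12$, and to differences of such solutions.

\begin{lemma}\label{lem:middle}
Let $\sqrt n/4\le x_-<x_+\le n^{5/4}$. Suppose that $(x^n\psi)''=x^{n-1}R$ and $|R'|\le2(|\psi|+|k|)$ on $[x_-,x_+]$. Set $N=\sup(x/x_-)^{2n/3}|J|$ and $E=|R(x_+)|+x_+|k|$. Then
\[
 |R(x)|\le2E+\frac{Cx}n\Big(\frac{x_-}x\Big)^{2n/3}N,\qquad
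 N\le C|J(x_-)|+\frac{Cx_+}{n^2}\Big(\frac{x_+}{x_-}\Big)^{2n/3}E .
\]
\end{lemma}

\begin{proof}
The first bound follows by integrating $R'$ from $x_+$. Insert it into
\begin{equation}\label{eq:volterra}
 x^n\psi(x)=x_-^n\psi(x_-)+(x-x_-)(x^n\psi)'(x_-)+\int_{x_-}^x(x-\xi)\xi^{n-1}R(\xi)\,d\xi
\end{equation}
and into the derivative of this formula. We obtain the second bound with the additional term $Cx_+^2n^{-3}N$, which is at most $N/2$.
\end{proof}

Let $X=K_0n^{3/2}$, where $K_0$ is a large constant fixed in the next proof. For $x\ge n$ define
\[
 \varpi_0=\Big(\frac n{\min(x,X)}\Big)^n,\qquad \varpi=\varpi_0\min\Big(1,\frac{X^2}{x^2}\Big),
\]
\[
 \|(\psi,k)\|=\frac{|k|}{\varpi(X)}+\sup\frac{|\psi-k|}{\varpi}+\sup\frac{|D\psi|+|D^2\psi|}{\varpi_0}.
\]

\begin{lemma}\label{lem:far}
For each $J_0\in\R^2$ with $|J_0|\le n^{-n/4}$ there are $k$ and a solution of \eqref{eq:ode} on $[n,\infty)$ with $J(n)=J_0$ and $\|(\psi,k)\|\le e^{Cn}|J_0|$. The map $J_0\mapsto(R(n),nk)$ is $C$-Lipschitz. For fixed $n$ and all $i$, $D^i(\psi-k)=O(x^{-2})$.
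\end{lemma}

\begin{proof}
With $P(D)=(D-1)(D+n)(D+n-1)$ we have $x^2R'=P(D)\psi$. So \eqref{eq:ode} is
\begin{equation}\label{eq:farlin}
 2x^{-2}P(D)\psi+\psi=k+f,
\end{equation}
where $f=(\psi-k)\big(1-(1-k)^{-1}(1-\psi)^{-1}\big)$. We first treat $f$ as a given function, with norm $\|f\|=\sup|f|/\varpi$.

\step{Step 1: A solution for given $k$ and $f$.}
On $[X,\infty)$ use the variable $\xi$ with $D=(x^2/2)^{1/3}\partial_\xi$. The operator on the left of \eqref{eq:farlin}, conjugated by $x^{-2}$, is $\partial_\xi^3+1$ plus lower order terms with coefficients $O(K_0^{-2/3})$. The characteristic roots of $\partial_\xi^3+1$ are off the imaginary axis. For large $K_0$ our operator therefore has an exponential dichotomy, and a right inverse on bounded functions with uniform bounds for three $\xi$-derivatives. We use it to solve for $\psi-k$, with right side $f+2n(n-1)kx^{-2}$.

Continue this solution to $[n,X]$ and put $W=x^n\psi$. Integrating $2R'=k+f-\psi$ from $X$ gives
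\[
 |W''(x)|\le X^{n-1}|R(X)|+X^n|k|+n^n\|f\|+\frac1{n}\sup_{[x,X]}|W| .
\]
Since $X/\sqrt n=K_0n$, Gronwall's inequality yields $\|(\psi,k)\|\le e^{Cn}(|k|/\varpi(X)+\|f\|)$.

\step{Step 2: Prescribing $J(n)$.}
For $f=0$ the equation is
\begin{equation}\label{eq:laplace}
 2xW'''-2(n-1)W''+W=kx^n .
\end{equation}
When $k=0$ it has the completely monotone solution $W_0=\int_0^\infty u^ne^{-x/u-u^2/4}du$. The equation gives $W_0''\le W_0$, and $W_0'^2\le W_0W_0''$. Together with Step~1, we obtain a two-dimensional space of solutions $(\psi,k)$ of \eqref{eq:laplace}. On this space
\begin{equation}\label{eq:far1}
 \|(\psi,k)\|\le e^{Cn}\big(|k|/\varpi(X)+|\psi(n)|\big).
\end{equation}
Apply Lemma~\ref{lem:middle} on $[n,n^{5/4}]$, where $E\le n^{C-n/4}\|(\psi,k)\|$. It gives
\begin{equation}\label{eq:far2}
 |R(n)|\le C|J(n)|+n^{-n/13}\|(\psi,k)\| .
\end{equation}

Let $Z(|\zeta|^2)$ be the kernel of $e^{-\Delta^2}$ on flat $\C^{n+1}$. It is a Schwartz function with $\int_0^\infty x^nZ\,dx=n!/\pi^{n+1}$. By \eqref{eq:stirling}, $\sup|Z|$, $|Z'(n)|$ and $|Z''(n)|$ are at most $e^{Cn}n^{-n/2}$. Self-similarity of the kernel gives $2xZ'''+2(n+2)Z''=Z$, which is the adjoint of \eqref{eq:laplace}. Multiplying \eqref{eq:laplace} by $Z$ and integrating over $[n,\infty)$, we find
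\[
 |k|\le e^{Cn}\varpi(X)\big(|J(n)|+|R(n)|\big).
\]
With \eqref{eq:far1} and \eqref{eq:far2} this gives $\|(\psi,k)\|\le e^{Cn}|J(n)|$. Hence $(\psi,k)\mapsto J(n)$ is an isomorphism on our space. It follows that \eqref{eq:farlin} has a solution $(\psi,k)$ with $J(n)=J_0$, linear in $(J_0,f)$, of norm at most $e^{Cn}(|J_0|+\|f\|)$.

\step{Step 3: The nonlinear equation.}
The actual $f$ is quadratically small, with $\|f\|\le C\|(\psi,k)\|^2$, and $e^{Cn}n^{-n/4}\to0$. The contraction principle gives a solution which is $e^{Cn}$-Lipschitz in $J_0$. The estimate \eqref{eq:far2} holds for differences of solutions, and $e^{Cn}\varpi(X)\to0$. This proves the claim about $(R(n),nk)$.

Finally, each $x^2D^i(\psi-k)$ grows at most polynomially. By induction on $i$, it solves the conjugated linearised equation with a bounded right side. By the exponential dichotomy it is bounded.
\end{proof}

\begin{proposition}\label{prop:exterior}
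There is $\varepsilon_0>0$, independent of $n$, with the following property. For $x_1\in[\sqrt n/4,4\sqrt n]$ and $|J_0|\le\varepsilon_0$ there are $k$ and a solution of \eqref{eq:ode} on $[x_1,\infty)$ with $J(x_1)=J_0$ and $|\psi|\le\frac12$. The values $k$ and $R(x_1)$ are continuous in $(x_1,J_0)$. On $[n,\infty)$ the solution is one of those in Lemma~\ref{lem:far}, and
\begin{equation}\label{eq:ext}
 |J|+\frac nx|R|\le C\Big(\frac{x_1}x\Big)^{2n/3}\quad\text{on }[x_1,n],\qquad
 \|(\psi,k)\|\le e^{Cn}n^{-n/3}.
\end{equation}
\end{proposition}

\begin{proof}
Consider $\psi\in C^1[x_1,n]$ with $N=\sup(x/x_1)^{2n/3}|J|\le\frac12$. Lemma~\ref{lem:far} assigns to $J(n)$ values $R(n)$ and $k$ with $|R(n)|+n|k|\le C(x_1/n)^{2n/3}N$. Define $R$ by integrating the second equation of \eqref{eq:ode} from $n$. Then define a new $\psi$ by \eqref{eq:volterra}, with data $J_0$ at $x_1$. By the estimates in Lemma~\ref{lem:middle}, this map has Lipschitz constant $C/n$ for the norm $N$, and it sends $0$ to a function of norm at most $C|J_0|$. Its fixed point is the required solution.
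\end{proof}

\subsection{The cap and the neck}

For
\[
 \frac1{2\sqrt n}\le a\le\frac2{\sqrt n},\qquad |k|\le n^{-n/2},
\]
consider the solution of \eqref{eq:ode} with
\[
 R(0)=n(n+1)a,\qquad \psi(x)=x\int_0^1(1-r)r^{n-1}R(rx)\,dr.
\]
Picard iteration shows that it is analytic near $0$ and continuous in $(a,k)$, with $\theta'(0)=-a$. Differentiation gives
\begin{align}
 x\psi'&=\psi-I,\qquad I(x)=\frac{x^2}2\int_0^1(1-r)r^n\Big(\frac1\theta-\kappa\Big)(rx)\,dr,\label{eq:first}\\
 \theta''&=\int_0^1(1-r)r^n\Big(\frac1\theta-\kappa+\frac12D\frac1\theta\Big)(rx)\,dr.\label{eq:second}
\end{align}
Let $s$ be the first point at which $\theta'=0$, or $R=-R(0)$, or $x=2/a$. Before $s$ the function $R$ is bounded, so $\theta$ is Lipschitz and $\int dx/\theta$ is bounded. Hence $\theta$ stays away from zero and the solution extends beyond $s$. Set
\[
 \eta=1-\frac{R(s)}{R(0)},\qquad y=n\Big(1-\frac xs\Big),\qquad \vt_n(y)=n\theta(x),\qquad \gamma_n=\frac{s^2}{2n}.
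\]
The cap is the region $y>0$, and the neck will be at $y=0$.

\begin{lemma}\label{lem:cap}
The functions $s$ and $\eta$ of $(a,k)$ are continuous, and $as\to1$ uniformly. We have $\eta=o(1)$ when $a=1/(2\sqrt n)$, and $\eta=2$ when $a=2/\sqrt n$. If $\eta_0\le\eta<2$ for a fixed $\eta_0>0$, then $\vt_n'(0)=0$ and
\begin{equation}\label{eq:capbound}
 c\min(y^{3/2},y)\le\vt_n(y)\le(1+o(1))y+o(1),\qquad 0\le y\le n.
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Step 1: The position of $s$.}
On $[0,s]$ the function $\theta$ decreases and $|R|\le R(0)+o(1)$. By \eqref{eq:second} and the smallness of $k$, we have $\theta''>0$ on $[1,s]$. Where $ax\le1-\varepsilon$ we have $\theta\ge\varepsilon/2$ and $R'=O(1/\varepsilon)$. Hence $R/R(0)\to1$ and $\psi'/a\to1$ there. Thus $as\ge1-o(1)$, and convexity gives $0\le\vt_n'\le1+o(1)$.

Suppose that $as\ge1+2\varepsilon$ along a sequence. By convexity, $\theta$ and $x\theta'$ tend to zero at $ax=1+\varepsilon$ and at $ax=1+2\varepsilon$. So $I\to1$ at both points. This is impossible because $I/x^2$ increases. Hence $as\to1$. Since $\theta''(s)>0$ and $R'(s)<0$, the first two stopping conditions are transversal. So $s$ and $\eta$ are continuous.

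\step{Step 2: The end values of $a$.}
If $\vt_n(0)\ge c$, then $\theta\ge\max(c/n,\,1-ax-o(1/n))$ on $[0,s]$. Therefore $\int_0^sdx/\theta=o(n^{3/2})$, and $\eta=o(1)$.

In the variable $y$, equation \eqref{eq:first} reads
\begin{equation}\label{eq:layer}
 \Big(1-\frac yn\Big)\vt_n'(y)=\psi-\gamma_n\Big(1-\frac yn\Big)^2\int_0^n\frac{u(1-u/n)^n\,du}{\vt_n(y+u-yu/n)}+O(1/n).
\end{equation}
If $\vt_n(0)\to0$, then Fatou's lemma at $y=0$ gives $\limsup\gamma_n\le1$. For $a=1/(2\sqrt n)$ we have $\gamma_n\to2$. So in that case $\vt_n(0)\ge c$ and $\eta=o(1)$.

Let $a=2/\sqrt n$ and suppose that $\theta'(s)=0$. Take the point $x<s$ with $\psi'(x)=a/2$. Then $ax\to1$, so $I(x)\to\frac12$ by \eqref{eq:first}. But convexity gives $\theta(rx)\ge(1-r)ax/2$, so $I(x)\le x/(an)\to\frac14$. This contradiction shows that $\eta=2$.

\step{Step 3: The bounds \eqref{eq:capbound}.}
If $\eta_0\le\eta<2$, then $\theta'(s)=0$, and $\vt_n(0)\to0$ by Step~2. This gives the upper bound. Equation \eqref{eq:layer} at $y=0$ gives $\vt_n(1)\ge c$, and then $\vt_n\ge cy$ for $y\ge1$ by convexity. For $0\le y\le1$, the last term in \eqref{eq:second} gives
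\[
 \vt_n''(y)\ge c\int_y^2(u-y)\Big(-\frac1{\vt_n}\Big)'(u)\,du-1\ge c\int_y^1\frac{du}{\vt_n(u)}-C .
\]
Integrating twice from $0$ and using monotonicity, we get $\vt_n(y)\ge cy^3/\vt_n(y)-Cy^2$. Hence $\vt_n\ge cy^{3/2}$ on $[0,1]$.
\end{proof}

Fix $\ell\ge2$ with $2(1+\ell)e^{-\ell}<\varepsilon_0$, and let $x_1=s(1+\ell/n)$ be the point $y=-\ell$.

\begin{proposition}\label{prop:soliton}
For all large $n$ there are $(a,k)$ for which the solution above is a soliton. It satisfies $\vt_n'(0)=0$, \eqref{eq:capbound}, and the conclusions of Proposition~\ref{prop:exterior} on $[x_1,\infty)$. In addition:
\begin{enumerate}
\item On $-\ell\le y<0$ we have $cny^2\le\vt_n\le Cny^2+o(1)$ and $|R|\le Cn^{-1/2}/|y|$.
\item As functions of $y$, $\theta\to\theta_\infty=1-(1+|y|)e^{-|y|}$ in $C^2_{\rm loc}(-\infty,0)$. The ratio $R/R(0)$ is bounded, and it tends to $1$ for $y>0$.
\item The measure $\gamma_n\,dy/(n\vt_n)$ on $[-\ell,n]$ has mass $1+o(1)$. For each $\varepsilon>0$ its mass outside $[-n^{-1/2},\varepsilon]$ is $o(1)$.
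\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1: Crossing the neck.}
Suppose that $\eta_0\le\eta\le3/2$. The first equation of \eqref{eq:ode} is
\begin{equation}\label{eq:theta}
 (x^n\theta)''=x^{n-2}\big(n(n-1)-xR\big),
\end{equation}
and $sR(0)=(1+o(1))n^2$. On $0\le y\le1$ we have $R\ge R(s)$. So $\vt_n''\le2\eta n$ and $\vt_n\le\vt_n(0)+\eta ny^2$ there. On $[s,x_1]$ we have $R\le R(s)+o(1)$, so $(x^n\theta)''\ge\frac\eta2(x^n)''$. Integrating from $s$ gives
\begin{equation}\label{eq:neck}
 \vt_n(y)\ge c\big(\vt_n(0)+\eta n\min(y^2,1)\big),\qquad -\ell\le y\le0,
\end{equation}
with $c$ independent of $\eta_0$. In particular the solution reaches $x_1$, and
\[
 \int_{-\ell}^0\frac{dy}{\vt_n}\le C\int_0^1\frac{dy}{\vt_n}+o(1).
\]
By the second equation of \eqref{eq:ode}, there is a constant $C_1$, independent of $\eta_0$, with
\[
 1-C_1\eta-o(1)\le R(x_1)/R(0)\le1-\eta+o(1).
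\]
Fix $\eta_0=1/(2C_1)$. Then $R(x_1)\ge R(0)/3$ when $\eta=\eta_0$, and $R(x_1)\le-R(0)/3$ when $\eta=3/2$.

\step{Step 2: Matching.}
On the closed set $\Sigma=\{\eta_0\le\eta\le3/2\}$, let $J_0$ be the point of the disc $\{|J|\le\varepsilon_0\}$ nearest to $J(x_1)$. Proposition~\ref{prop:exterior} gives an exterior solution, with values $\tilde k=o(n^{-n/2})$ and $\tilde R(x_1)=O(n^{-1/2})$. Let $F$ be $R(x_1)-\tilde R(x_1)$ truncated to $[-1,1]$. By Step~1, $F$ extends continuously by $1$ to $\{\eta\le\eta_0\}$ and by $-1$ to $\{\eta\ge3/2\}$. Extend $\tilde k$ continuously, with the same bound.

By Lemma~\ref{lem:cap} and the Poincar\'e--Miranda theorem, the map $(F,k-\tilde k)$ vanishes at some $(a,k)$, necessarily in $\Sigma$. At this point $R(x_1)=O(n^{-1/2})$, and \eqref{eq:neck} gives the bound for $R$ in (1). Thus $R/R(0)\to0$ boundedly on $[-\ell,0)$. Now \eqref{eq:theta} gives the upper bound for $\vt_n$ in (1), and the convergence to $\theta_\infty$ on $[-\ell,0)$. By the choice of $\ell$ we get $|J(x_1)|<\varepsilon_0$, so $J_0=J(x_1)$. The two solutions therefore have the same $k$ and the same Cauchy data at $x_1$, and they form a soliton.

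The convergence for $y<-\ell$ follows from \eqref{eq:ext}. The mass in (3) equals $sn^{-2}(R(0)-R(x_1)+\kappa x_1/2)=1+o(1)$. The lower bounds for $\vt_n$ give the rest of (3), and hence $R/R(0)\to1$ for $y>0$.
\end{proof}

From now on $g_S$ denotes this soliton. We normalise $z$ by $\rho=\log x$ at $x=X$, and put
\[
 \varrho=\log x-\rho=\int_x^X\frac{\psi\,dx}{x\theta},\qquad\text{so that}\quad z=e^{-\varrho/2}\zeta .
\]
The preceding estimates give $\varrho\ge-C$ on $[0,X]$ and $R'\le\min(1,Cn/x^2)$ everywhere. For $x\ge n$ they give
\begin{equation}\label{eq:tail}
 |\psi|+|D\psi|+|xR|+\frac{|\varrho|}{\log x}\le e^{Cn}n^{-n/3}\varpi_0 .
\end{equation}

\subsection{The limiting profile}

By \eqref{eq:capbound}, \eqref{eq:layer} and dominated convergence, every sequence $n\to\infty$ has a subsequence along which $\gamma_n\to\gamma>0$ and $\vt_n\to\vt$ locally uniformly on $[0,\infty)$. The limit is convex, $\vt(0)=\vt'(0)=0$, and
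\begin{equation}\label{eq:limit}
 \vt'(y)=1-\gamma\int_0^\infty\frac{ue^{-u}\,du}{\vt(y+u)},\qquad\text{hence}\qquad(1-\partial_y)^2\vt'=1-\frac\gamma\vt .
\end{equation}
Since $\vt\ge cy^{3/2}$ near $0$, we have $\vt''=O(y^{-1/2})$ and $\vt'=O(y^{1/2})$ there.

\begin{lemma}\label{lem:limit}
We have $\gamma\le1$, $\vt\le y\vt'$, $\vt\ge\gamma y^2/(1+y)$ and $\vt'\ge y/(1+y)$.
\end{lemma}

\begin{proof}
By convexity $u/\vt(u)$ decreases, which is the second claim. By \eqref{eq:limit} at $y=0$, the measure $d\pi=\gamma ue^{-u}du/\vt(u)$ has mass one. Since $\vt(u)\le u$, we get $\gamma\le1$. Also $1\ge\pi([0,y])\ge\gamma y(1-e^{-y})/\vt(y)$, which gives the third claim. The density of $\pi$ with respect to $e^{-u}du$ decreases, so $\int u\,d\pi\le1$. By Jensen's inequality,
\[
 \vt'(y)=\int\Big(1-\frac{\vt(u)}{\vt(y+u)}\Big)d\pi\ge\int\frac y{y+u}\,d\pi\ge\frac y{1+y}.\qedhere
\]
\end{proof}

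\section{Estimates for the linearised flow}\label{sec:linear}

\subsection{Reduction to an adjoint eigenfunction}

Let $\cW=L^2(\C^n,(1+x)^{-n-9/4}dV)$. This space contains $(1+x)^\beta$ for $\beta<9/8$, so it contains $\cG$. Norms without a subscript are unweighted $L^2$ norms.

\begin{theorem}\label{thm:linear}
For large $n$ there is a bounded projection $\Pi:\cW\to\cG$, commuting with the semigroup $e^{-\sigma\cB}$, such that $\|e^{-\sigma\cB}(1-\Pi)\|_{\cW\to\cW}\le C(n)e^{-11\sigma/10}$.
\end{theorem}

The proof occupies this section. We begin with $n$ fixed. The linearised flow along $\Phi_t$ is uniformly parabolic on a manifold of bounded geometry, so \eqref{eq:B} defines a strongly continuous semigroup on $\cW$. The curvature of $g_S$ decays quadratically. Integration by parts therefore shows that for each $\varepsilon>0$ there is $\chi\in C_c^\infty$ with
\[
 \re\langle(\cB+\chi^2)v,v\rangle_{\cW}\ge(9/8-\varepsilon)\|v\|_{\cW}^2 .
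\]
By Duhamel's formula and local smoothing, $e^{-\sigma\cB}-e^{-\sigma(\cB+\chi^2)}$ is compact. Hence the spectral subspace $\mathcal E$ for $\re\lambda\le11/10$ is finite dimensional, and the stated decay holds on its complement \cite[Section~V.3]{EN}. It remains to prove that $\mathcal E=\cG$.

If not, a left eigenvector of $\cB$ on $\mathcal E/\cG$ gives a smooth function $w\ne0$ and a number $\lambda$ with $\re\lambda<9/8$, such that $(1+x)^{n/2+9/8}w\in L^2$ and
\begin{equation}\label{eq:adjoint}
 \int w\,(\cB-\lambda)v=0\quad(v\in C_c^\infty),\qquad \int wv=0\quad(v\in\cG).
\end{equation}
After projecting onto a spherical harmonic, and conjugating if necessary, we may assume that $w=f(x)Y$ is as in Lemma~\ref{lem:form}. We suppose that such a $w$ exists for infinitely many $n$, and derive a contradiction.

\subsection{The far field}

\begin{lemma}\label{lem:farfield}
We have $\|(1+x/X)^nw\|\le e^{Cn}\|w\|$ and $\|w\|_{L^2(x\ge2n^{5/4})}=o(\|w\|)$. Moreover,
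\begin{equation}\label{eq:energy}
 2\langle Lw,w\rangle=(n/2+\re\lambda)\|w\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Normalise $\|w\|=1$. In this proof $\partial$ and $\Delta$ are Euclidean derivatives in $\zeta$. We have $\langle Lu,v\rangle=\langle Au,Av\rangle$, where $A$ is a constant multiple of the part of the Hessian that anticommutes with the complex structure. The flat operator $A_0$ satisfies $\langle A_0u,A_0v\rangle=\langle\Delta u,\Delta v\rangle$. By \eqref{eq:tail},
\begin{equation}\label{eq:pert}
 |(A-A_0)u|\le n^{-n/4}\big(|\partial^2u|+|\partial u|/|\zeta|\big)\qquad\text{on }x\ge n .
\end{equation}

\step{Step 1: A weighted estimate of Agmon type.}
Let $h(x)$ be the square of a smooth function with compact support in $\{x\ge n\}$. Put $u=hw$ and
\[
 \Omega=|\partial^2h|+|\Delta h|+|\partial h|^2/h+|\partial h|/|\zeta| .
\]
By the Leibniz rule, pointwise $\langle Aw,A(h^2w)\rangle=\langle Au+B_1,Au+B_2\rangle$ with $|B_i|\le C(|\partial h||\partial w|+\Omega|w|)$. Integrating by parts once gives
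\[
 \big\||\partial h|\partial w\big\|^2\le C\|\Omega w\|\big(\|\Delta u\|+\|\Omega w\|\big).
\]
The Hardy and Rellich inequalities give $n^2\|u/x\|+n\big\||\partial u|/|\zeta|\big\|\le C\|\partial^2u\|$, and so $\|Au\|\ge c\|\partial^2u\|$ by \eqref{eq:pert}. Taking $v=h^2\bar w$ in \eqref{eq:adjoint}, we obtain
\begin{equation}\label{eq:agmon}
 c\|\partial^2u\|^2+\int\Big[\frac{cn^4}{x^2}-\frac{C\Omega^2}{h^2}+\frac{Dh}h-\frac n2-\re\lambda\Big]|u|^2\le0 .
\end{equation}

Let $h$ rise from $0$ to $1$ on $[n,2n]$. Beyond $2n$, let $\log h$ be a smoothing, at unit scale, of a piecewise linear function of $\log x$. Its slope is $bn$ up to $n^{5/4}$, then $-bn$ up to $n^{3/2}$, and then $n$. In the first two ranges $\Omega\le Cbn^2h/x$, and in the third $\Omega\le Cn^2h/x$. For a small fixed $b$, the bracket in \eqref{eq:agmon} is thus at least $1$, except where $x/n$ or $x/n^{3/2}$ lies in a fixed compact subset of $(0,\infty)$. In those two regions $h$, $|Dh|$ and $\Omega$ are at most $e^{Cn}$. Hence
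\[
 \|\partial^2(hw)\|+\|hw\|\le e^{Cn}.
\]
To justify this weight, first lower the slope to $n/2+9/8$ beyond a large radius, where the bracket stays positive. Cut off beyond a second radius, and let the second and then the first tend to infinity.

Write $|w|_2=|w|+|\partial w|+|\partial^2w|$. We have shown that
\begin{equation}\label{eq:weighted}
 \big\|(1+x/X)^n|w|_2\big\|_{L^2(x\ge2n)}\le e^{Cn},\qquad
 \big\||w|_2\big\|_{L^2(n^{5/4}\le x\le2n^{5/4})}\le n^{-cn}.
\end{equation}
This proves the first claim. It also allows $v=\bar w$ in \eqref{eq:adjoint}, which gives \eqref{eq:energy}.

\step{Step 2: The outer part almost solves the flat equation.}
Let $\chi$ rise from $0$ to $1$ on $[n^{5/4},2n^{5/4}]$. Put $w_o=\chi w$ and $\cB_0=2\Delta^2+D$. Test \eqref{eq:adjoint} with $\chi v$, and use \eqref{eq:pert} and \eqref{eq:weighted}. For smooth $v$ with bounded derivatives this gives
\begin{equation}\label{eq:approx}
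 \Big|\int w_o(\cB_0-\lambda)v\Big|\le n^{-cn}\big\|(1+x/X)^{-n}|v|_2\big\| .
\end{equation}
By \eqref{eq:stirling}, $\|(1+x/X)^{-n}(1+x)^2\|\le e^{Cn}n^{n/4}$.

Let $Q$ be a monomial of degree at most two in $\zeta,\bar\zeta$. By \eqref{eq:gauge} and \eqref{eq:tail}, there is $v_Q\in\cG$ with $|v_Q-Q|\le n^{-n/4}x^2$ on $x\ge n$ and $|v_Q|\le n^C$ on $x\le2n^{5/4}$. The last region has volume $e^{O(n)}n^{n/4}$. Since $\int wv_Q=0$,
\begin{equation}\label{eq:moments}
 \Big|\int w_oQ\Big|\le n^{-cn}n^{n/4}.
\end{equation}

\step{Step 3: The flat semigroup.}
Take $v_0$ with $\|v_0\|=1$. The solution of $\partial_\sigma v=-\cB_0v$ is
\[
 v_\sigma(\zeta)=\big(e^{-(1-e^{-2\sigma})\Delta^2}v_0\big)(e^{-\sigma/2}\zeta).
\]
For $t\ge\frac12$, the derivatives of $e^{-t\Delta^2}v_0$ up to order three are bounded by $e^{Cn}n^{-n/4}$, by \eqref{eq:stirling}. So the norm on the right of \eqref{eq:approx} is at most $e^{Cn}(1+\sigma^{-1/2})$ for $v=v_\sigma$. Put $m(\sigma)=\int w_ov_\sigma$. Then $|m'+\lambda m|\le n^{-cn}(1+\sigma^{-1/2})$.

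For $\sigma\ge1$, Taylor expansion to second order and \eqref{eq:moments} give $|m(\sigma)|\le n^{-cn}+e^{C_2n-3\sigma/2}$ for a constant $C_2$. Since $\re\lambda<9/8$,
\[
 |m(0)|\le Ce^{9\sigma/8}n^{-cn}+e^{C_2n-3\sigma/8}.
\]
Taking $\sigma=4C_2n$ shows that $\|w_o\|=o(1)$.
\end{proof}

\subsection{Concentration at the edge of the cap}

Regard $f$ as a function $f_n$ of $y$. Let $\mu_n=(1-y/n)^{n-1}$, and normalise $\int|f_n|^2\mu_n\,dy=1$. We pass to subsequences without comment.

\begin{lemma}\label{lem:conc}
For large $n$, the bidegree $(l,m)$ is $(0,0)$, $(0,1)$ or $(1,1)$. The functions $f_n$ converge weakly in $H^2_{\rm loc}(0,\infty)$ to a function $f_\infty$, and $f_n\mu_n^{1/2}\to f_\infty e^{-y/2}\mathbf 1_{y>0}$ in $L^2$. If $\nu=0$, then also
\begin{equation}\label{eq:small}
 \int_{y<0}(s/x)^2|f_n|^2\mu_n\,dy\le Cn^{-2},\qquad
 \int(x/s)^2\vt_n^2|f_n''|^2\mu_n\,dy\le C,
\end{equation}
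and $|f_\infty'|\le C/y$ and $|f_\infty|\le C(1+|\log y|)$ on $(0,1]$.
\end{lemma}

\begin{proof}
\textbf{Step 1: The exterior and the higher harmonics.}
In \eqref{eq:form} we have $-\nu R'\ge-1$ if $m\le1$, and $-\nu R'\ge-o(1)\Lambda_2/x^2$ if $m\ge2$. By \eqref{eq:energy}, each of the other three terms is therefore at most $Cn\|w\|^2$.

On $[x_1,\infty)$ we have $\theta\ge\frac12$. Integrating $(x^j|f|^2)'$ over this interval gives
\[
 \int_{x_1}^\infty(j-4\nu)x^{j-1}|f|^2\le2\int_{x_1}^\infty x^j|f||\nabla f| .
\]
If $\nu\le n/20$, apply this to $f$ with $j=n-2$, and to $\nabla f$ with $j=n$. If $\nu>n/20$, use $\Lambda_2\ge cn^4$ instead. In both cases
\begin{equation}\label{eq:hardy}
 \|w/x\|^2_{L^2(x\ge x_1)}\le Cn^{-3}\|w\|^2 .
\end{equation}
With Lemma~\ref{lem:farfield}, this shows that $\|w\|_{L^2(x\ge x_1)}=o(\|w\|)$.

If $m\ge2$, then $\Lambda_2\ge2n(n-1)$, so $2\langle Lw,w\rangle\ge(2-o(1))n\|w\|^2/\gamma_n$. This contradicts \eqref{eq:energy}, because $\gamma\le1$.

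\step{Step 2: No loss of mass.}
Let $m\le1$ and $\nabla_y=-(s/n)\nabla$. Let $f^0=xe^{-\nu\rho}$, so that $\nabla f-f/x=f^0\partial_x(f/f^0)$. Then \eqref{eq:form} and \eqref{eq:energy} give
\begin{equation}\label{eq:layerenergy}
 \int\Big[\frac{x^2}{s^2}\vt_n^2|\nabla_y^2f_n|^2+\frac{2\Lambda_1}n\vt_n\Big|f^0\partial_y\frac{f_n}{f^0}\Big|^2+\frac{\gamma_n\nu}{\vt_n}|f_n|^2\Big]\mu_n\,dy\le\frac{\gamma_n}2+o(1).
\end{equation}
So $f_n$ is bounded in $H^2_{\rm loc}(0,\infty)$.

For $y\ge1$ we have $\vt_n\ge cy$ and $0\le\partial_y\varrho\le C/y$. Each of the weights $p=y\mu_n$, $yx^2\mu_n$ and $y|f^0|^2\mu_n$ thus satisfies $\int_y^np\le C(1-y/n)p(y)$. Apply Hardy's inequality twice to $f_n$ if $m=0$, and once to $f_n/f^0$ if $m=1$. We obtain $\int_1^ny|f_n|^2\mu_n\le C$, so no mass escapes to $y=\infty$.

By \eqref{eq:hardy} and \eqref{eq:layerenergy}, $f_n$ and $\nabla_yf_n$ are $O(1/n)$ at $y=-\ell$. Suppose that $\nu=0$. Since $\vt_n\ge cny^2$ on $[-\ell,0]$, Hardy's inequality gives $\int_{-\ell}^0|f_n|^2\le Cn^{-2}$. This proves \eqref{eq:small}. Since $\vt_n\ge cy^{3/2}$ on $(0,1]$, the Cauchy--Schwarz inequality gives $|f_n'|\le C/y$ and $|f_n|\le C(1+|\log y|)$ there.

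Suppose that $\nu=\frac12$. On $[-\ell,-n^{-2/3}]$ the oscillation of $\rho$ is $o(1)$, and the same Hardy inequality applies to $e^{\nu\rho}f_n$. On $[-n^{-2/3},\varepsilon]$ we have $\vt_n\le2\varepsilon$, so the last term in \eqref{eq:layerenergy} bounds the mass by $C\varepsilon$. In both cases no mass is lost on $y\le0$ or at $y=0$.
\end{proof}

\subsection{The three remaining harmonics}

We use a form of the Poincar\'e inequality of Chen and Wang \cite{ChenWang}.

\begin{lemma}\label{lem:poincare}
Let $\mu$ be a positive smooth integrable density on $(0,\infty)$. Let $Z>0$ be smooth, with $Z\mu\to0$ at both ends. Suppose that $F=-(Z\mu)'/\mu$ is $\mu$-integrable and $F'>0$. Then every $q\in L^2(\mu)$ with $\int q\mu=0$ satisfies $\int|q|^2\mu\le\int(Z/F')|q'|^2\mu$.
\end{lemma}

\begin{proof}
We may assume that $\int\mu=1$. For $y_1<y_2$ we have
\[
 |q(y_2)-q(y_1)|^2\le\big(F(y_2)-F(y_1)\big)\int_{y_1}^{y_2}|q'|^2/F'.
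\]
Integrate against $\mu(y_1)\mu(y_2)$, and use $\int F\mu=0$ and $\int_y^\infty F\mu=Z\mu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
We exclude the three cases left by Lemma~\ref{lem:conc}. The following observation will be used twice. Suppose that $|v|\le e^{Cn}n^{-n/3}x\varpi_0$ for $x\ge n$. Then $\int_n^\infty(1+x/X)^{-2n}|v|^2x^{n-1}dx\le e^{Cn}n^{n/3}$, while $s^n=e^{O(n)}n^{n/2}$. By Lemma~\ref{lem:farfield},
\begin{equation}\label{eq:negligible}
 \int_{x\ge n}|vf_n|\mu_n\,dy\le n^{-cn}.
\end{equation}

\step{Step 1: Bidegree $(0,1)$.}
The functions $\partial_i\Phi$ and $\bar z_i$ have radial factors $f^0=\sqrt x\,e^{\varrho/2}$ and $\sqrt x\,e^{-\varrho/2}$. Hence $f_n$ is orthogonal to $v=2\sqrt x\sinh(\varrho/2)$. By \eqref{eq:tail}, the estimate \eqref{eq:negligible} applies to $v$. By Proposition~\ref{prop:soliton}(3), $\varrho\ge cn$ at $y=1$. Put
\[
 \mu(y)=\exp\Big(\int_1^y\frac{du}{\vt(u)}-y\Big).
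\]
Divide $v$ by its value at $y=1$. On $x\le n$, the function $v\mu_n^{1/2}$ then tends to $\mu^{1/2}\mathbf 1_{y>0}$ in $L^2$. Here we use $\partial_y\varrho\le C/y$ for $y\ge1$, and \eqref{eq:ext} for $y\le-\ell$.

Write $f_\infty e^{-y/2}=q\mu^{1/2}$. Passing to the limit, also in \eqref{eq:layerenergy}, gives
\begin{equation}\label{eq:three}
 \int q\mu=0,\qquad\int|q|^2\mu=1,\qquad\int\vt|q'|^2\mu\le\frac\gamma4 .
\end{equation}
Take $Z=1+y$ in Lemma~\ref{lem:poincare}. Then $F=y-(1+y)/\vt$, and $F'\ge1+1/(y\vt)$ by Lemma~\ref{lem:limit}. That lemma also gives $\vt\ge(y-1)/2$, so $4\vt+4/y>1+y$. Therefore $Z/F'<4\vt\le4\vt/\gamma$, which contradicts \eqref{eq:three}.

\step{Step 2: Bidegree $(1,1)$.}
Let $H_0=\int_0^\infty f_\infty e^{-y}dy$. Suppose first that $H_0=0$. Then \eqref{eq:three} holds with $q=f_\infty$ and $\mu=e^{-y}$. For $Z=\sqrt y$ we have $Z/F'=4y^2/(1+2y)<4\vt/\gamma$, again a contradiction. So $H_0\ne0$.

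Write $f=xq/s$, and put $U=x^2q_x$ and $H=\int_0^x\xi^{n+1}q\,d\xi$. By \eqref{eq:form}, the form of $L$ on $xqY$ is $\int(\theta^2|U_x|^2+2n\theta|U|^2/x^2)x^{n-1}dx$. Hence \eqref{eq:adjoint}, integrated once from the origin, is
\begin{equation}\label{eq:ode11}
 2(x^{n-1}\theta^2U_x)_x=4n\theta x^{n-3}U+x^nq+(\lambda-1)H/x^2 .
\end{equation}
Divide by $s^n$ and use the variable $y$. On $y>0$ all terms but the last are bounded as distributions, and $ns^{-n-2}H\to\int_y^\infty f_\infty e^{-u}du\not\equiv0$. Thus $\lambda=O(n)$.

By \eqref{eq:small}, $nq$ converges weakly in $H^2_{\rm loc}(-\infty,0)$ to a function $\tilde q$, and both $\tilde q$ and $\theta_\infty\tilde q''$ lie in $L^2(e^{-y}dy)$. Dividing \eqref{eq:ode11} by $ns^n$ gives $(e^{-y}\theta_\infty^2\tilde q'')'=0$. Since $1/\theta_\infty$ is not square integrable at $0$, the function $\tilde q$ is affine, and hence zero. So $nq\to0$ uniformly on $[-2,-1]$.

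Let $\chi(y)$ rise from $0$ to $1$ on $[-2,-1]$. Multiply \eqref{eq:ode11} by $\chi x/\theta$, integrate, and move all derivatives off $q$. The terms containing derivatives of $\chi$ are $O(n^2s^n\sup_{[-2,-1]}|q|)=o(ns^n)$. In the other terms we use the identity
\[
 2\big(x^2(x^{n-1}(\theta-x\theta'))'\big)'=x^{n-1}\big(2n(n-1)+\kappa x^2-x^2/\theta\big),
\]
which follows from \eqref{eq:ode}. The terms in $q/\theta$ cancel, and
\[
 (\lambda-1)\int\frac{\chi H}{x\theta}\,dx=\int\chi x^{n-1}q\,\big(2n(n+1)-\kappa x^2\big)dx+o(ns^n).
\]
The integral on the right is $2ns^n(H_0+o(1))$. By Proposition~\ref{prop:soliton}(3), so is the integral on the left. Thus $\lambda\to2$, contradicting $\re\lambda<9/8$.

\step{Step 3: Bidegree $(0,0)$: the limit equation.}
Put
\[
 G(x)=\int_0^x(x-\xi)\xi^{n-1}f\,d\xi=s^{n+1}n^{-2}\Gamma_n(y).
\]
Integrating \eqref{eq:adjoint} twice from the origin gives
\begin{equation}\label{eq:ode00}
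 2x^{n+1}\theta^2f_{xx}=xG_x+(\lambda-1)G .
\end{equation}
For $y\ge0$ we have $\Gamma_n\to\Gamma=\int_y^\infty(u-y)f_\infty e^{-u}du\not\equiv0$. As in Step~2, $(\lambda-1)/n$ is bounded. Its limit $\delta$ satisfies $\re\delta\le0$, and
\begin{equation}\label{eq:lim00}
 e^{-y}\vt^2f_\infty''=\gamma(\delta\Gamma-\Gamma'),\qquad\Gamma''=e^{-y}f_\infty .
\end{equation}

By Proposition~\ref{prop:soliton}(1), \eqref{eq:ext}, \eqref{eq:small} and \eqref{eq:negligible}, the integral of $|Rf_n|\mu_n$ over $y<-n^{-1/2}$ is $O(1/n)$. Since $R\in\cG$, it follows that
\begin{equation}\label{eq:orth}
 \int_{y>-n^{-1/2}}Rf_n\mu_n\,dy=O(1/n).
\end{equation}
Dividing by $R(0)$ gives $\Gamma'(0)=0$. By Hardy's inequality, $\Gamma$ and $\Gamma'$ lie in $L^2(e^ydy)$, and $f_\infty'\in L^2([1,\infty),e^{-y}dy)$. These facts, together with the bounds for $f_\infty$ and $\vt$ near $0$, remove the boundary terms in the two computations on $(0,\infty)$ below.

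Suppose that $\Gamma(0)=0$. Multiply the first equation in \eqref{eq:lim00} by $e^y\bar\Gamma/\vt^2$, integrate, and take real parts. This gives
\[
 \int_0^\infty e^y|\Gamma''|^2\le\gamma\int_0^\infty\frac{\vt-2\vt'}{2\vt^3}\,e^y|\Gamma|^2 .
\]
By Lemma~\ref{lem:limit}, the quotient is nonpositive for $y\le2$. For $y\ge2$ it is at most $(\vt-\frac43)/(2\vt^3)\le\frac1{24}$. By Hardy's inequality the left side is at least $\frac1{16}\int e^y|\Gamma|^2$. Since $\gamma\le1$, this is impossible. So $\Gamma(0)\ne0$.

\step{Step 4: Bidegree $(0,0)$: the eigenvalue.}
Let $x_e$ be the point $y=-n^{-1/2}$. Divide \eqref{eq:ode00} by $x\theta$, integrate over $[0,x_e]$, and use $1/\theta=\kappa-2R'$. We obtain
\[
 2\int_0^{x_e}x^n\theta f_{xx}\,dx=(\kappa G-2RG_x)(x_e)+2\int_0^{x_e}Rfx^{n-1}dx+(\lambda-1)\int_0^{x_e}\frac{G}{x\theta}\,dx .
\]
Divide by $2s^{n-1}$. The first two terms on the right tend to zero, by $|R(x_e)|\le C$ and \eqref{eq:orth}. The last is $(\lambda-1)(\Gamma(0)+o(1))$, by Proposition~\ref{prop:soliton}(3). By \eqref{eq:small} and the Cauchy--Schwarz inequality, the left side tends to
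\[
 I_\infty=\int_0^\infty e^{-y}\vt f_\infty''\,dy .
\]
Hence $\lambda\to1+I_\infty/\Gamma(0)$, and in particular $\delta=0$. Now \eqref{eq:lim00} gives $I_\infty=-\gamma\int\Gamma'/\vt$. On the other hand, three integrations by parts and \eqref{eq:limit} give
\[
 I_\infty=\int_0^\infty\big((1-\partial_y)^2\vt\big)\Gamma''=-\int_0^\infty\Big(1-\frac\gamma\vt\Big)\Gamma'=\Gamma(0)-I_\infty .
\]
Thus $\lambda\to3/2$, contradicting $\re\lambda<9/8$. All cases are excluded, so $\mathcal E=\cG$ for all large $n$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

Put $\beta=21/20$. Choose $n_0\ge3$ so that for $n\ge n_0$, Proposition~\ref{prop:soliton} and Theorem~\ref{thm:linear} hold and $\kappa<\beta$. From now on $n\ge n_0$ is fixed, constants may depend on $n$ and $M$, and functions are real. We give $\cG$ an inner product for which the eigenspaces of $\cB$ are orthogonal.

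\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\textbf{Step 1: Insert a cone point.}
We may assume that $\varphi=0$. Choose a $U(n)$-invariant K\"ahler potential $\Psi$ on $\C^n\setminus\{0\}$ which equals $\Phi_0+\mathrm{const}$ near $0$ and $|z|^2$ near infinity. For this it suffices to interpolate the positive increasing function $\Psi_\rho$.

Take a chart of $M$ in which $\omega=\ddb(|z|^2+O(|z|^3))$. For small $\epsilon$, cut off the cubic term at scale $\epsilon$ and replace $|z|^2$ by $\epsilon^2\Psi(z/\epsilon)$. This gives a continuous potential $\varphi_*=O(\epsilon^2)$ which defines a smooth K\"ahler metric off one point. Its Calabi energy is $\cC(0)+O(\epsilon^{2n-4})$. We fix $\epsilon$ so that both errors are much smaller than $\varepsilon$. After dilating the coordinates, $\omega_{\varphi_*}=\ddb\Phi_0$ on a coordinate ball $B$.

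\step{Step 2: A family of comparison flows.}
We start the flow at time $-\tau_0$, and $o(1)$ now refers to $\tau_0\to0$. Let $\chi\in C_c^\infty(B)$ equal $1$ on $\frac12B$. Consider small parameters $\ba=(T,z_0,A,h)$, where $T>-\tau_0$, $z_0\in\C^n$, $A$ is Hermitian, and $h$ is a pluriharmonic polynomial of degree at most two. Put $z^\ba=e^A(z-z_0)$ and
\[
 \varphi^\ba_t=\varphi_*+\chi\big(\Phi_{t-T}(z^\ba)+h(z)-\Phi_0(z)\big)+t(1-\chi)R_{\varphi_*},\qquad-\tau_0\le t<T .
\]
These are smooth K\"ahler potentials. The error $E=R_{\varphi^\ba_t}-\partial_t\varphi^\ba_t$ vanishes on $\frac12B$. Elsewhere it is smooth in all variables up to $t=T$, and it vanishes for $t=0$ and $\ba=0$. So its parabolic $C^\alpha$ norm tends to zero with $\tau_0$ and $\ba$.

Let $\tau=T-t$ and $r=(\tau+r_\ba^4)^{1/4}$. Here $r_\ba^2=\Phi_0(z^\ba)$ on $\frac12B$, and $r_\ba$ is smooth and uniformly positive elsewhere. Consider backward parabolic cylinders of radius $cr$ and length $cr^4$, truncated at time $-\tau_0$. By self-similarity, the comparison flows have uniformly bounded geometry on these cylinders after rescaling by $r$. Let $[u]_{t_1}$ be the supremum, over cylinders ending by time $t_1$, of $r^{-2\beta}$ times the rescaled parabolic $C^{4,\alpha}$ norm of $u$.

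By \eqref{eq:gauge}, the derivative at $\ba=0$ of $\ba\mapsto\Phi_{-1-T}(z^\ba)+h$ identifies the parameter space with $\cG$. Let $\delta$ be small, and let $b\in\cG$ with $|b|\le2\delta$. If $(\hat T,\hat z,\hat A,\hat h)$ corresponds to $\tau_0^{(\beta-1)/2}b$, set
\[
 \ba(b)=\big(\tau_0\hat T,\ \tau_0^{\kappa/4}\hat z,\ \hat A,\ \tau_0^{1/2}\hat h(\tau_0^{-\kappa/4}\,\cdot)\big).
\]
Since $\beta>\max(1,\kappa)$, we have $\ba(b)=o(1)$ and $T=o(\tau_0)$.

Let $\mathcal U$ be the set of smooth potentials within distance less than $\tau_0^2$ of $\varphi^0_{-\tau_0}$ in the spatial version of the norm $[\,\cdot\,]$. For fixed $\tau_0$ this norm is equivalent to the $C^{4,\alpha}$ norm, so $\mathcal U$ is open and nonempty. Fix a Calabi flow $\varphi(t)$ with $\varphi(-\tau_0)\in\mathcal U$.

\step{Step 3: The equation for the difference.}
For each $b$, the function $u=\varphi(t)-\varphi_t^{\ba(b)}$ solves
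\[
 \partial_tu=\delta R(u)+\mathcal N(u)+E .
\]
Since $r$ is bounded and $\beta>1$, the rescaled $C^\alpha$ norm of $\mathcal N(u)$ is at most $C[u]^2r^{2\beta-4}$ while $[u]$ is small. Let $\chi_1\in C_c^\infty(\frac12B)$ equal $1$ on $\frac14B$. Define $v$ by
\[
 \chi_1u=\tau^{\beta/2}v(\tau^{-\kappa/4}z^\ba,\sigma),\qquad \sigma=-\tfrac12\log\tau .
\]
In these variables $r^2$ is comparable to $\tau^{1/2}(1+x)$. The commutator with $\chi_1$ is supported where $x$ is comparable to $\tau^{-1/2}$. By \eqref{eq:B},
\begin{equation}\label{eq:v}
 \partial_\sigma v=-(\cB-\beta)v+F,\qquad|F|\le C\big([u]^2+\tau[u]\big)(1+x)^\beta .
\end{equation}
The elements of $\cG$, and the second derivatives of the model with respect to the parameters, are $O((1+x)^{\max(1,\kappa)})$. By Taylor's formula, at the initial time
\begin{equation}\label{eq:initial}
 [u]\le C\delta+o(1),\qquad v=-b+o(1)\ \text{ in }\cW .
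\end{equation}

\step{Step 4: An a priori estimate.}
We claim that the following holds if $K$ is large, then $\delta$ is small, and then $\tau_0$ is small. If $t_1<T$, $[u]_{t_1}\le K\delta$, and $|\Pi v|\le3\delta$ up to time $t_1$, then $[u]_{t_1}\le K\delta/2$.

Indeed, $\|F\|_\cW\le C(K^2\delta^2+\tau_0K\delta)$, which is much smaller than $\delta$. Since $\beta<11/10$, Theorem~\ref{thm:linear} and Duhamel's formula give $\|v\|_\cW\le C\delta$, with $C$ independent of $K$.

Let $\epsilon_1$ be small. The points with $\tau\ge\epsilon_1r^4$ correspond to a bounded range of $x$. At such points, local parabolic estimates in terms of the $L^2$ norm and the initial data give $|u|\le C(\epsilon_1)\delta r^{2\beta}$. From any other point, go back in time until $\tau=\epsilon_1r^4$ or $t=-\tau_0$. This takes time at most $2\epsilon_1r^4$, during which $|\partial_tu|\le CK\delta r^{2\beta-4}$. So everywhere
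\[
 |u|\le\big(C(\epsilon_1)+C\epsilon_1K\big)\delta r^{2\beta}.
\]
The Schauder estimates on the cylinders now give
\[
 [u]_{t_1}\le C(\epsilon_1)\delta+C\epsilon_1K\delta+CK^2\delta^2+o(1).
\]
The claim follows by choosing $\epsilon_1$, $K$, $\delta$ and $\tau_0$ in this order.

By continuity and short-time existence \cite{ChenHe}, the flow therefore exists and satisfies $[u]\le K\delta$ for as long as $t<T$ and $|\Pi v|\le3\delta$.

\step{Step 5: Choice of the parameters.}
The eigenvalues of $\cB$ on $\cG$ are at most $\max(1,\kappa)<\beta$. By \eqref{eq:v}, $|\Pi v|$ has positive derivative whenever $\delta\le|\Pi v|\le3\delta$.

Suppose that for every $b$ there is a first time $t(b)<T$ with $|\Pi v|\ge\delta$. By this transversality, $t(b)$ is continuous in $b$. So $b\mapsto\Pi v|_{t(b)}$ is a continuous map from the ball $\{|b|\le2\delta\}$ to $\cG\setminus\{0\}$. On the boundary $t(b)=-\tau_0$, and the map is $-b+o(1)$ by \eqref{eq:initial}. It has nonzero degree there, which is impossible.

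Hence there is $b$ for which the flow exists on $[-\tau_0,T)$, with $[u]\le K\delta$ throughout.

\step{Step 6: The singularity.}
Let $p$ be the point $z^\ba=0$. Higher Schauder estimates give $|\nabla^iu|\le C_ir^{2\beta-i}$. Thus $g(t)$ is uniformly equivalent to the comparison metric and $|\Rm|\le Cr^{-2}$. This proves (1).

In the coordinates $\tau^{-\kappa/4}z^\ba$, the metric $\tau^{-1/2}g(t)$ has the potential $\Phi+\tau^{(\beta-1)/2}v$. It converges to $\Phi$ smoothly on compact sets. Since $R(0)=n(n+1)a>0$, this proves (2), and shows that the flow does not extend past $T$. Its life span is $T+\tau_0<2\tau_0$.

In the coordinates $\zeta$, the metric $g_S$ is uniformly equivalent to the Euclidean metric. So it satisfies the scale invariant Sobolev inequality. The comparison metrics are rescalings of $g_S$ on $\frac12B$, and are uniformly smooth outside $\frac14B$. A partition of unity gives (3).

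Finally, as $\tau_0\to0$, the elements of $\mathcal U$ converge to $\varphi_*$ uniformly, and in $C^4$ away from the cone point. Their Calabi energies converge as well, because $|R|\le Cr^{-2}$ and $n>2$. For small $\tau_0$ the set $\mathcal U$ therefore has all the stated properties.
\end{proof}

\subsection{Proof of Corollary~\ref{cor:main}}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
For (1), choose $\varphi$ with $\cC(\varphi)<c$ and apply Theorem~\ref{thm:main} with $\varepsilon<c-\cC(\varphi)$. The set $\mathcal U$ lies in $\{\cC<c\}$, is $C^\infty$-open, and contains no potential with a global flow.

For (2), choose $\varphi_0\in\mathcal U$. By the theorem of Tian \cite{Tian} and Zelditch \cite{Zelditch}, the Fubini--Study potentials defined by orthonormal bases of $H^0(M,\mathcal L^j)$ converge to $\varphi_0$ in $C^\infty$. They lie in $\mathcal U$ for large $j$, and so do the potentials of all nearby bases.
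\end{proof}

\end{document}
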